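\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\mc}{\mathcal}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\title{Confluence of punctures and the Hitchin metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Hitchin's equation on a compact Riemann surface when simple poles of the Higgs field collide. We prove that every moduli space of wild Higgs bundles with generic residues, of any rank, genus and irregular class (twisted or not), is a smooth limit of moduli spaces of tame Higgs bundles of the same dimension, as a hyperk\"ahler manifold. In particular, the wild Hitchin spaces of Painlev\'e type are limits of Hitchin spaces of the four-punctured sphere.
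\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the behavior of Hitchin's hyperk\"ahler metric \cite{Hit} when poles of the Higgs field run together. The metric was constructed by Konno \cite{Ko} and Nakajima \cite{Na} for simple poles (the \emph{tame} case), and by Biquard and Boalch \cite{BB} for untwisted poles of higher order (the \emph{wild} case). The question is whether the wild metrics are limits of the tame ones.

That irregular singularities come from collisions of regular ones is a classical principle for the hypergeometric and Painlev\'e equations. For Hitchin systems it is used in physics to take decoupling limits (see Gaiotto--Moore--Neitzke \cite{GMN} and Gaiotto--Teschner \cite{GT}), and Inaba \cite{In1} states it as an expectation for moduli spaces of connections. On the algebraic side, Inaba \cite{In2} and Hiroe \cite{Hir} deformed moduli spaces of untwisted irregular connections to moduli spaces of regular singular ones. On the metric side, the results we know of keep the punctures apart. Kim and Wilkin \cite{KW} varied the parabolic weights. Fredrickson--Yae \cite{FY} and Heller--Heller--Meneses \cite{HHM} obtained hyperpolygon spaces as limits of tame spaces of rank two, and \cite{FY} asks more generally how gauge theory describes degenerations from one type of gravitational instanton to another.

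Here we prove the convergence of the metrics under confluence (Theorem \ref{main}). Let $\mc M$ be a wild Hitchin space with arbitrary irregular classes and weights and with generic residues. We construct tame Hitchin spaces $\mc M_t$ of the same rank and dimension on the same curve, and embeddings into $\mc M_t$ of any compact part of $\mc M$, under which the hyperk\"ahler structures converge in $C^\infty$ as $t\to0$. The harmonic bundles converge too, and the number of colliding punctures is the smallest possible. The precise condition on the residues is given by Definition \ref{deftype} and Hypothesis \ref{hyp}. It allows repeated untwisted eigenvalues. We do not treat residues with a nilpotent part, different weights inside one eigenspace, or repeated twisted eigenvalues.

In the twisted case, branch points of the spectral curve may run into the collision point, and curvature may concentrate there. We never identify the resulting bubbles. Instead we control them by algebraic data, and the proof has three ingredients. The first is the description of wild Higgs bundles as sheaves on a blown-up ruled surface, due to Kontsevich--Soibelman \cite{KS}, Szab\'o \cite{Sz} and Diaconescu--Donagi--Pantev \cite{DDP}. Families of such surfaces were studied by Rains \cite{Ra} and Lee--Lee \cite{LL}. We move the centers of the blow-ups to distinct fibers, and the spectral curve near the collision then remains a disjoint union of simple pieces. The second is the estimate of Li and Mochizuki \cite{LM2} for metrics compatible with a symmetric pairing, which Mochizuki and Szab\'o \cite{MS} applied to large Higgs fields. Together with a determinant computation, it identifies the limit of the harmonic metrics. The third is that a holomorphic function on the spectral curve produces a harmonic $1$-form whose $L^2$-norm is controlled by the maximum principle. Forms of this kind also occur in \cite{Mo4}. They show that no part of the norm of a tangent vector is lost in the bubbles.

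As an application, we obtain the wild rank two spaces of Painlev\'e type from the four-punctured sphere (Corollary \ref{painleve}). These spaces give the ALG and ALG$^*$ geometries studied in \cite{CL,Cao}, so this answers the question of \cite{FY} for these families.

\subsection*{Organization}

Section \ref{s2} recalls the Hitchin equation and the Hitchin metric. Sections \ref{s3} and \ref{s4} are algebraic: we construct the spectral surface and unfold it. In Section \ref{s5} we prove the convergence of the harmonic metrics, and in Section \ref{s6} that of the moduli spaces.

\section{The Hitchin equation}\label{s2}

\subsection{Harmonic metrics}

Let $(E,\theta)$ be a Higgs bundle of rank $n$ on a Riemann surface, with a Hermitian metric $h$. In a coordinate $z$ and a holomorphic frame, write $\theta=Ydz$, let $H$ be the matrix of $h$, and put $A=H^{-1}\partial_zH$ and $\nabla=\partial_z+[A,\cdot\,]$. For a section $s$ of $\End E$,
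\[
D''s=\partial_{\bar z}s\,d\bar z+[Y,s]\,dz,\qquad D's=\nabla s\,dz+[Y^*,s]\,d\bar z .
\]
The metric is \textbf{harmonic} if
\begin{equation}\label{hitchin}
K_h:=\partial_{\bar z}A-[Y,Y^*]=0 .
\end{equation}
Globally we regard $K_h$ as an endomorphism by means of a fixed area form. We write $\Delta=\partial_z\partial_{\bar z}$, use the Hilbert--Schmidt norm on endomorphisms, and denote $L^2$-norms by $\|\cdot\|$.

If $h$ is harmonic, then $\|D's\|=\|D''s\|$ for compactly supported $s$. Moreover, \eqref{hitchin} and the Jacobi identity give
\begin{equation}\label{bochner}
D''G=0\quad\Longrightarrow\quad D''D'G=0,\quad \Delta|G|^2=|D'G|^2 .
\end{equation}
To compare two metrics we use
\[
\sigma(h,k)=\log\frac{\tr(k^{-1}h)+\tr(h^{-1}k)}{2n}.
\]
This is nonnegative and vanishes only when $h=k$. It is at most the operator norm of $\log(k^{-1}h)$, and differs from that norm by at most $\log 2n$. We need the following known results.

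\begin{thm}\label{known}\hfill
\begin{enumerate}
\item \cite[Lemma 3.1]{Si1} We have $\Delta\sigma(h,k)\ge-|K_h|-|K_k|$. If $h,k$ are mutually bounded on a punctured disc and $K_h,K_k$ are bounded, then the difference of their Chern connections is $L^2$ near the puncture.
\item \cite{Do,LM1} On a compact surface with nonempty boundary there is a unique harmonic metric with given boundary values. For a smoothly convergent sequence of Higgs bundles, harmonic metrics that are locally uniformly bounded above and below subconverge smoothly in the interior.
\item \cite[\S5]{Si1} If $h=ke^s$ is harmonic on a compact surface and $s$ vanishes on the boundary, then $\|D''s\|^2\le C(1+\sup|s|)\sup|s|\int|K_k|$, where $C=C(n)$.
\item \cite{Si2,Mo2} If $h$ is harmonic on a disc of radius $\delta$, on which the eigenvalues of $Y$ are bounded by $M$, then $|Y|\le C(n)(M+\delta^{-1})$ at the center.
\item \cite{LM2} Suppose that $Y$ has distinct eigenvalues at some point and is symmetric for a nondegenerate holomorphic symmetric pairing. Then there is a harmonic metric for which the induced map $E\to E^*$ is an isometry.
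\item \cite[\S7.2]{Mo1} On a punctured $w$-disc, let $h$ be harmonic for a direct sum of rank one Higgs bundles whose Higgs fields are meromorphic and differ pairwise by poles of order at least two. Then the eigenprojections satisfy $|\Pi_l-\Pi_l^*|=O(e^{-c/|w|})$ for some $c>0$.
\end{enumerate}
\end{thm}

\subsection{Wild Higgs bundles}

Let $X$ be a compact Riemann surface and $D\subset X$ a nonempty finite set, with a coordinate $z$ centered at each $p\in D$. An \textbf{exponent} at $p$ is a pair $(r,\lambda)$, where $\lambda\in w^{-1}\C[w^{-1}]dw$ is a polar part on the cover $z=w^r$ whose $r$ conjugates are distinct. It is \textbf{twisted} if $r>1$.

\begin{defn}\label{deftype}
A \textbf{type} $\tau$ of rank $n$ consists of pairwise nonconjugate exponents $(r_j,\lambda_j)$ at each $p\in D$, with multiplicities $m_j\ge1$ and weights $\beta_j\in\mathbb R$, such that $\sum r_jm_j=n$ at each $p$. It is \textbf{tame} if all $r_j=1$ and all poles are at most simple.

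A Higgs bundle of type $\tau$ is a holomorphic bundle $E$ on $X$ with a Higgs field $\theta$ on $X\setminus D$, such that near each $p$
\begin{equation}\label{normal}
(E,\theta)=\bigoplus_j\pi_{j*}(V_j,\lambda_j+\varphi_j),\qquad \pi_j(w)=w^{r_j},
\end{equation}
where $(V_j,\varphi_j)$ is a holomorphic Higgs bundle of rank $m_j$ on the $w$-disc. A metric is \textbf{adapted} if near each $p$ it is mutually bounded with the model
\begin{equation}\label{model}
|v|^2=\sum_j\sum_{\pi_j(w)=z}|w|^{2\beta_j}\,\frac{|v_j(w)|^2}{|\pi_j'(w)|},
\end{equation}
written in holomorphic frames of the $V_j$.
\end{defn}

Let $\mc M_\tau$ be the set of isomorphism classes of simple Higgs bundles of type $\tau$ that have an adapted harmonic metric. By \cite{Si2,BB,Mo3}, these are the stable ones with $\deg E+\sum m_j\beta_j=0$, and the metric is unique up to a constant factor.

\begin{hyp}\label{hyp}
Every twisted exponent of $\tau$ has multiplicity one.
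\end{hyp}

We assume this throughout. It is vacuous for untwisted types and in ranks two and three. For any given irregular classes, generic residues lead to a type in which all multiplicities are one.

On a common cover of a punctured disc around $p$, the bundle splits into \emph{sheets}, one copy of $V_j$ for each conjugate of $\lambda_j$. Accordingly, an endomorphism $s$ has a \textbf{diagonal part}, which is an endomorphism of each $V_j$, and an off-diagonal part $s'$. The polar parts on two sheets are different, so near $p$
\begin{equation}\label{gap}
|[Y,s']|\ge c\,|s'|/|z| .
\end{equation}

\subsection{The Hitchin metric}

Fix a point $(E,\theta,h)$ of $\mc M_\tau$. Let $\mc B$ be the $L^2$-closure of $D''C_c^\infty(X\setminus D,\End E)$.

\begin{lemma}\label{exact}
Suppose that $s\in W^{1,2}_{loc}(X\setminus D)$, that $D''s\in L^2$, and that the diagonal part of $s$ is square integrable on the $w$-discs. Then $D''s\in\mc B$.
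\end{lemma}

\begin{proof}
The two parts of $s$ are preserved by $D''$ and are orthogonal for \eqref{model}. By \eqref{gap}, $|s'|/|z|\in L^2$, so $s'$ can be cut off on the annuli $\epsilon\le|z|\le2\epsilon$ with an error tending to zero. The diagonal part is an $L^2$ matrix function of $w$ whose $\bar\partial$ is $L^2$ away from $0$. Hence it is in $W^{1,2}$ near $0$, and is a $W^{1,2}$-limit of smooth functions vanishing near $0$. On this part $D''$ is bounded from $W^{1,2}$ to $L^2$.
\end{proof}

\begin{lemma}\label{poincare}
A section with $D's=D''s=0$ is a constant scalar.

Moreover, let a sequence of Higgs bundles with metrics converge to $(E,\theta,h)$ smoothly on compact subsets of $X\setminus D$. Let $s_\nu$ be endomorphisms, on domains exhausting $X\setminus D$, with $\|D's_\nu\|+\|D''s_\nu\|\le C$. After subtracting constant scalars, a subsequence converges weakly in $W^{1,2}_{loc}$ to a section $s$ that satisfies the hypotheses of Lemma \ref{exact}.
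\end{lemma}

\begin{proof}
If $D's=D''s=0$, then $s$ is parallel, hence bounded, and it is diagonal by \eqref{gap}. So it extends to an endomorphism of $(E,\theta)$, which is simple.

For the second statement, arrange that $\tr s_\nu$ has mean zero on a fixed disc $O$. The covariant derivatives of $s_\nu$ are bounded in $L^2$. If $\|s_\nu\|_{L^2(O)}$ were unbounded, the normalized sections would subconverge to a nonzero scalar whose trace has mean zero, which is absurd. So $s_\nu$ is bounded in $W^{1,2}_{loc}$. For a weak limit $s$, we have $D''s\in L^2$ and $|s|$ has finite Dirichlet integral. By conformal invariance, $|s|$ is square integrable on the $w$-discs.
\end{proof}

We will see in Proposition \ref{family} that $\mc M_\tau$ is a complex manifold with local universal families. Trivialize such a family smoothly, using holomorphic frames of the $V_j$ near $D$. The derivative of $\bar\partial+\theta$ along a tangent vector $v$ is then a $D''$-closed $1$-form $\eta$. Near $D$ it equals $\bigoplus\pi_{j*}\dot\varphi_j$, so it is $L^2$. By Lemma \ref{exact}, its class modulo $\mc B$ does not depend on the trivialization. We call any smooth form in this class a \textbf{representative} of $v$, and put
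\begin{equation}\label{metric}
g(v,v)=\inf_{s\in C_c^\infty(X\setminus D)}\|\eta+D''s\|^2,\qquad \Omega(v,v')=\int_X\tr(\eta\wedge\eta').
\end{equation}
The shortest representative is the $L^2$-harmonic one. So for untwisted types, and up to constant normalizations, $g$ and $\Omega$ are the metric and the holomorphic symplectic form of the hyperk\"ahler structure of \cite{Ko,Na,BB}.

The form $g$ is positive definite for every type. Indeed, if $\eta\in\mc B$, then $\eta=D''s$ with $s$ as in Lemma \ref{poincare}. Near $D$ the form $\eta$ is diagonal and of type $(1,0)$. Hence $s$ is holomorphic there, is diagonal by \eqref{gap}, and extends over $w=0$. Thus the deformation is trivial to first order, and $v=0$.

\section{Spectral surfaces}\label{s3}

Let $k_p\ge1$ be the least integer such that $z^{k_p}\lambda_j/dz$ is bounded for all exponents at $p$, and put $D_0=\sum k_p\,p$. The ruled surface $\mathbb P(K_X(D_0)\oplus\mc O)$ carries the tautological form $y\,dz$ and the $2$-form $\omega=dy\wedge dz$. The latter has no zeros. Its polar divisor is twice the section at infinity $X_\infty$, plus the pullback of $D_0$.

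For each exponent consider the map
\[
\phi_j(w,\xi)=(w^{r_j},\ \lambda_j+\xi\,dw)\in T^*(X\setminus D),\qquad \phi_j^*\omega=d\xi\wedge dw .
\]
For bounded $\xi$ and small $w\neq0$ these maps are injective and have disjoint images, since different sheets have different polar parts. The next statement is essentially in \cite{KS}. We include a proof because we use the construction.

\begin{prop}\label{surface}
There is a sequence of blow-ups of the ruled surface, at points $q_1,\dots,q_N$ lying on the successive polar divisors of $\omega$ and not on $X_\infty$, with the following property. On the resulting surface $S$, each $\phi_j$ extends to an open embedding of a neighborhood of $\{w=0\}$ into the complement of the polar divisor. The images $e_j$ of the lines $\{w=0\}$ are disjoint.
\end{prop}

\begin{proof}
At the start, each $\phi_j$ contracts the line $\{w=0\}$ to a point outside $X_\infty$. Suppose that at some stage $\phi_j$ contracts the line to a point $q$. Then $q$ lies on the polar divisor, since otherwise $\phi_j^*\omega$ would vanish along the line. Blow up $q$. The form $\omega$ still has no zeros. The order of vanishing of the Jacobian of $\phi_j$ along the line drops, and those of the other maps do not increase. So after finitely many steps no line is contracted.

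Suppose now that $\phi_j$ has a point of indeterminacy, and resolve it by blow-ups of the source. Some exceptional curve $\Gamma$ is not contracted. Near a general point of $\Gamma$ the resolved map is finite and generically injective, hence biholomorphic. So the pullback of $\omega$ does not vanish along $\Gamma$. But $d\xi\wedge dw$ vanishes along every exceptional curve, a contradiction.

Thus $\phi_j$ is holomorphic, has finite fibers and is generically injective near the line. It is therefore an open embedding there, and its image misses the polar divisor because $\phi_j^*\omega$ is holomorphic. If two of the lines met, the open images of the corresponding maps would overlap where $w\ne0$, which is impossible.
\end{proof}

The set $S^\circ=T^*(X\setminus D)\cup\bigcup_je_j$ is open in $S$. A Higgs bundle of type $\tau$ defines a pure one-dimensional sheaf $\mc L$ with compact support in $S^\circ$ and with $c_1(\mc L)\cdot e_j=m_j$. Away from $D$ it is the usual spectral sheaf, and near $e_j$ it is the spectral sheaf of $(V_j,\varphi_j)$ in the coordinates $(w,\xi)$.

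Conversely, the support of such a sheaf is finite over $X$, because the fibers of $S^\circ\to X$ contain no compact curves. Its direct images under $w$ and under the projection to $X$ give back \eqref{normal}. This correspondence preserves morphisms and flat families.

\section{Unfolding of the spectral surface}\label{s4}

\subsection{Moving the centers}

Let $\DD$ be a small disc with coordinate $t$. Near each $p$ put $z_i(t)=it$ for $1\le i\le k_p$, and let $D_t$ be the divisor formed by all these points. On the family of surfaces $\mathbb P(K_X(D_t)\oplus\mc O)$, the polar divisor of $\omega$ is $2X_\infty+\sum_i\mc F_i$, where $\mc F_i=\{z=z_i(t)\}$.

We extend the blow-ups of Proposition \ref{surface} to this family one at a time. At each stage the polar divisor keeps this form, where $\mc F_i$ is an effective divisor, flat over $\DD$, whose fiber at $t\ne0$ is the strict transform of $\{z=z_i(t)\}$. The next center $q_a$ lies on some $\mc F_i$. Choose a germ of curve in $\mc F_i$ through $q_a$ that lies neither in $\{t=0\}$ nor in the earlier exceptional divisors. After replacing $t$ by a power of $t$, this curve is a section. Blow it up, pull back all the divisors, and subtract the new exceptional divisor from the chosen $\mc F_i$.

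We obtain a smooth family $\mc S\to\DD$ with $S_0=S$. For small $t\ne0$, the surface $S_t$ is the blow-up of the ruled surface at \emph{distinct} points of the fibers over the reduced divisor $D_t$. The complement of its polar divisor is therefore the surface $S^\circ$ of a collection of tame exponents $\mu_a(t)\,dz/(z-z_i(t))$, one for each blow-up. The residues $\mu_a(t)$ are meromorphic at $t=0$.

Let $\mc E_a\subset\mc S$ be the total transform of the $a$-th exceptional divisor, and let $c_{aj}$ be the multiplicity of $e_j$ in $\mc E_a\cap S_0$. Choose any real numbers $\alpha_a$ with
\begin{equation}\label{weights}
\sum_ac_{aj}\alpha_a=\beta_j\quad\text{for all }j,\qquad\text{and put}\qquad m_a'=\sum_jc_{aj}m_j .
\end{equation}
Such $\alpha_a$ exist because the system is triangular: $c_{aj}=1$ for the blow-up that creates $e_j$, and $c_{aj}=0$ for the later ones. Let $\tau_t$ be the tame type with residues $\mu_a(t)$, multiplicities $m_a'$ and weights $\alpha_a$. Note that $m_a'=c_1(\mc L)\cdot\mc E_a$ and $\sum m_a'\alpha_a=\sum m_j\beta_j$.

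We use the relative moduli space of simple sheaves \cite{AK,KO}, which may be non-Hausdorff. By the usual obstruction theory (see \cite[\S2.A]{HL}), for a smooth projective family over a smooth base $T$, its germ at $\mc L$ is cut out in $T\times\Ext^1(\mc L,\mc L)$ by $\dim\Ext^2(\mc L,\mc L)$ equations, and it carries a universal sheaf.

\begin{prop}\label{family}
Suppose $\mc M_\tau\neq\emptyset$. The centers can be adjusted for $t\ne0$ so that the relative moduli space is smooth over $\DD$ along $\mc M_\tau$. Near $\mc M_\tau$, its fibers have dimension $d=2+c_1(\mc L)^2$. They parametrize Higgs bundles of type $\tau$ for $t=0$, and of type $\tau_t$ for $t\neq0$.
\end{prop}

\begin{proof}
Over a disc around one puncture, translation by $\kappa\,dz/(z-z_1(t))$ is an automorphism of the ruled surface preserving $\omega$. Move all the centers over this disc by it. This gives a family over the $(t,\kappa)$-bidisc.

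Let $\mc L$ represent a point of $\mc M_\tau$. The canonical bundle is trivial near its support, so $\dim\Ext^2(\mc L,\mc L)=1$ by Serre duality and $\dim\Ext^1(\mc L,\mc L)=d$ by Riemann--Roch. The moduli germ $Z\subset\{(t,\kappa)\}\times\C^d$ is thus defined by one equation, and all its components have dimension at least $d+1$. Nearby sheaves are pure and avoid the polar divisor, so they are Higgs bundles of the corresponding types.

Apply the residue theorem to $\tr\theta$. At points of $Z$ with $t=0$ it gives $\kappa=0$. So $Z\cap\{t=0\}$ has dimension at most $d$, and the part of $Z$ where $t\ne0$ is dense. There the residue theorem gives
\[
n\kappa+\rho(t)=0,\qquad \rho(t)=\sum_am_a'\mu_a(t).
\]
Hence the meromorphic function $\rho$ tends to $0$ along a sequence $t\to0$. It is therefore holomorphic, with $\rho(0)=0$. Now $Z$ lies set-theoretically in the smooth germ $\{\kappa=-\rho(t)/n\}\times\C^d$, which has dimension $d+1$, so it fills this germ. The function $\rho$ does not depend on $\mc L$, and we restrict the family to the curve $\kappa=-\rho(t)/n$.
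\end{proof}

From now on, $\mc S$ and $\tau_t$ refer to the adjusted family.

\subsection{The local form near a collision}

Fix $x\in\mc M_\tau$ and a chart $\DD\times B$ of the relative moduli space centered at $x$, where $B\subset\C^d$ is a ball. Write $(E_b,\theta_b)$ for the Higgs bundle at $b=(t,b')$. We shrink the chart when needed. The word ``adapted'' refers to $\tau_t$ if $t\ne0$ and to $\tau$ if $t=0$.

Let $q\in e_j$ be a point of the spectral curve of $x$. Extend $(w,\xi)$ to coordinates $(t,w,\xi)$ on $\mc S$ near $q$, with $w=z$ if $r_j=1$. After changing $\xi$ by an integration, we have $\omega=d\xi\wedge dw$ on every fiber. Let $\zeta_a$ be a local equation of $\mc E_a$. At $t=0$ it is $w^{c_{aj}}$ times a unit.

\begin{lemma}\label{blocks}
Over a small disc $U_4$ around $p$, the family $(E_b,\theta_b)$ is a direct sum of \textbf{blocks}, one for each such point $q$ over $p$, of the following two kinds.
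\begin{enumerate}
\item If $r_j=1$, the block is $(\mc O^m,\lambda_t+\varphi_b)$, where $\varphi_b$ is holomorphic and $\lambda_t$ is a scalar meromorphic form depending only on $t$. Each $\zeta_a$ may be taken to be $1$ or some $z-z_i(t)$.
\item If $r=r_j>1$, the block is the direct image of the structure sheaf of a graph $\Sigma_b=\{\xi=\gamma_b(w)\}$. The projection $\pi_b=z|_{\Sigma_b}$ has degree $r$, and $1,w,\dots,w^{r-1}$ is a frame. The matrix $Y_b$ is multiplication by $y_b=y|_{\Sigma_b}$, and $\prod_i(z-z_i(t))\,Y_b$ is holomorphic in $(z,b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $U_4$ and $b$, the part of the spectral curve over $U_4$ lies in disjoint coordinate neighborhoods of the points $q$. This gives the direct sum.

If $r_j=1$, then $y\,dz-\xi\,dz$ is closed on each fiber, so it is a form $\lambda_t$ in $z$ alone. We let $\varphi_b$ be multiplication by $\xi\,dz$. Near $q$, the divisor $\mc E_a$ is empty or is the smooth hypersurface $\{z=z_i(t)\}$.

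If $r_j>1$, then $m_j=1$. So the direct image under $w$ is a line bundle, on which $\xi$ acts by a function $\gamma_b(w)$. Since $\pi_b=w^r$ for $t=0$, Weierstrass division gives the frame. Finally, $\prod_i(z-z_i(t))\,y$ is the fiber coordinate of $K_X(D_t)$.
\end{proof}

We choose $U_4$ so small that each twisted block at $b=0$ has distinct eigenvalues on $\overline U_4\setminus\{p\}$. Fix concentric discs $U_1\Subset U_2\Subset U_3\Subset U_4$. The same letters will denote the unions of these discs over all $p$. We identify $E_b$ with $E_0$ smoothly on $X$ and holomorphically in $b$, using the frames of Lemma \ref{blocks} over $U_3$.

\section{The confluence limit of harmonic metrics}\label{s5}

In this section we fix a sequence $b_\nu\to0$, and pass to subsequences freely. An index $\nu$ stands for $b_\nu$.

\subsection{Near the colliding punctures}

\begin{lemma}\label{dirichlet}
On $U_2$ or $U_3$, the Higgs bundle $(E_b,\theta_b)$ and each of its blocks have adapted harmonic metrics with any given smooth boundary values.
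\end{lemma}

\begin{proof}
Take a metric $k$ with these boundary values that equals \eqref{model} near the punctures. Then $K_k$ is bounded: near a puncture it is the commutator of $\varphi_j/dz$ with its adjoint, up to sign, on an untwisted summand, and it vanishes on a twisted one. Remove $\epsilon$-discs around the punctures and solve the Dirichlet problem with boundary values $k$. By Theorem \ref{known}(1), the solutions $h$ satisfy $\sigma(h,k)\le C(R^2-|z|^2)$, where $R$ is the radius of the disc and $C$ is independent of $\epsilon$. Let $\epsilon\to0$.
\end{proof}

\begin{prop}\label{local}
Along a subsequence, each block has adapted harmonic metrics $k_\nu$ on $U_3$ that converge smoothly on compact subsets of $U_3\setminus\{p\}$. The limit $k_0$ is an adapted harmonic metric of the block at $b=0$.
\end{prop}

\begin{proof}
For an untwisted block, let $k_b'$ be the harmonic metric of $(\mc O^m,\varphi_b)$ on $U_3$ whose boundary value is the identity matrix. By Theorem \ref{known}(1),(2), these metrics are uniformly bounded and subconverge smoothly on $U_3$. Put $k_b=\prod_a|\zeta_a|^{2\alpha_a}k_b'$. The limit is adapted by \eqref{weights}.

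Now take a twisted block. If $t=0$, the model \eqref{model} is harmonic, so we assume $t\ne0$. The matrix $Y_b$ is symmetric for the nondegenerate residue pairing
\[
(u,u')=\sum_{\pi_b(w)=z}\frac{u(w)u'(w)}{\pi_b'(w)} .
\]
Let $c_b$ be a harmonic metric on $U_4\setminus D_t$ given by Theorem \ref{known}(5). Where the eigenvalues $y_l$ are distinct, choose eigenvectors $v_l$ with $(v_l,v_l)=1$. They are orthonormal for the metric $k_b^\circ$ defined by $|u|^2=\sum|u(w)|^2/|\pi_b'(w)|$. The eigenprojections are
\[
\Pi_l=v_l\otimes(v_l,\cdot\,)=\prod_{l'\ne l}\frac{Y_b-y_{l'}}{y_l-y_{l'}} .
\]
For the metric $c_b$, both $v_l$ and the dual vector $(v_l,\cdot\,)$ have norm $|\Pi_l|^{1/2}$. Let $\delta$ be the distance from $z$ to $D_t$. Theorem \ref{known}(4) gives $|Y_b|\le C\delta^{-k_p}$ on $\overline U_3$. Hence, with $C$ independent of $b$,
\begin{equation}\label{compatible}
\sigma(c_b,k_b^\circ)\le C+C\log^+\frac{\delta^{-k_p}}{\min_{l\ne l'}|y_l-y_{l'}|}\qquad\text{on }\overline U_3 .
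\end{equation}

By Rouch\'e's theorem, the discriminant of $\prod_i(z-z_i)Y_b$ has a bounded number of zeros in $U_4$. The ramification indices of $\pi_b$ are at most $r$, and the weights are fixed. So \eqref{compatible} gives a constant $L$, \emph{independent of $b$}, such that every adapted metric $k$ satisfies
\[
\sigma(k,c_b)\le L\log\frac1{|z-z_i|}+O(1)\qquad\text{as }z\to z_i .
\]
Here the $O(1)$ may depend on $b$ and $k$. Let $k_b$ be the adapted harmonic metric on $U_3$ with boundary values $c_b$. The function $\sigma(k_b,c_b)$ is subharmonic and vanishes on $\partial U_3$. By the maximum principle it is at most $L$ times the sum of the Green's functions of $U_3$ with poles at the $z_i$. Together with \eqref{compatible}, this shows that $k_\nu$ subconverges on $U_3\setminus\{p\}$ to a harmonic metric $k_0$, and that near $p$
\begin{equation}\label{moderate}
\sigma(k_0,k_0^\circ)\le C\log(1/|z|).
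\end{equation}

We next compute the determinant. Let $\beta^{(i)}$ be the sum of the numbers $\alpha_a(\Sigma_b\cdot\mc E_a)$ over the blow-ups above $z_i$. Since $k_b$ is adapted, the function
\[
\log|1\wedge w\wedge\dots\wedge w^{r-1}|_{k_b}-\sum_i\beta^{(i)}\log|z-z_i|
\]
is harmonic on all of $U_3$. These functions converge on a circle, hence inside it. The intersection number $\Sigma_b\cdot\mc E_a$ is constant and equals $c_{aj}$, so $\sum_i\beta^{(i)}=\beta_j$. Therefore
\begin{equation}\label{det}
|1\wedge w\wedge\dots\wedge w^{r-1}|_{k_0}\asymp|z|^{\beta_j}.
\end{equation}
The model \eqref{model} satisfies the same estimate, by the Vandermonde formula.

Finally, pull back by $z=w^r$ and compute in the coordinate $w$. Let $\varepsilon_l$ be the section equal to $1$ on the $l$-th sheet and $0$ on the others. The conjugates of $\lambda_j$ are distinct and have the same residue, so Theorem \ref{known}(6) applies. Thus the $\varepsilon_l$ are asymptotically orthogonal, and $\Pi_l$ and $[Y,Y^*]$ are bounded. The curvature formula for a subbundle and \eqref{bochner} give
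\[
\big|\Delta\log|\varepsilon_l|^2\big|\le C+|\nabla\Pi_l|^2\le C+\Delta|\Pi_l|^2 .
\]
The right side has a bounded potential. So $\log|\varepsilon_l|$ is the sum of a bounded function and a harmonic function on the punctured disc. By \eqref{moderate}, it equals $\beta'\log|w|+O(1)$ for some $\beta'$, and by the deck symmetry $\beta'$ does not depend on $l$. Hence $k_0$ is mutually bounded with the model for some weight. By \eqref{det}, that weight is $\beta_j$.
\end{proof}

From now on $k_\nu$ and $k_0$ denote the direct sums of these metrics over all blocks.

\subsection{Convergence on the whole curve}

Fix an adapted harmonic metric $h_0$ of $(E_0,\theta_0)$.

\begin{prop}\label{global}
Along a subsequence, $(E_\nu,\theta_\nu)$ has adapted harmonic metrics $h_\nu$ that converge to $h_0$ smoothly on compact subsets of $X\setminus D$. They satisfy $\sigma(h_\nu,k_\nu)\le C$ on $U_1$.
\end{prop}

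\begin{proof}
Let $h_\nu'$ be the adapted harmonic metric on $U_2$ with boundary values $h_0$. The function $\sigma(h_\nu',k_\nu)$ is bounded and subharmonic, so it is at most its maximum on $\partial U_2$, which is bounded in $\nu$. Since $k_0$ and $h_0$ are mutually bounded, there is a constant $C'$ such that
\[
\limsup_\nu\ \sup_{|z|=\rho}\sigma(h_\nu',h_0)\le C'\qquad\text{for all small }\rho>0 .
\]
Let $R$ be the radius of $U_2$. On the annulus $\rho\le|z|\le R$, Theorem \ref{known}(1) gives $\Delta\sigma(h_\nu',h_0)\ge-o(1)$, so
\[
\limsup_\nu\sigma(h'_\nu,h_0)\le C'\,\frac{\log(R/|z|)}{\log(R/\rho)} .
\]
Letting $\rho\to0$, we see that $h_\nu'\to h_0$ locally uniformly on $U_2\setminus D$, and hence smoothly.

Patch $h_\nu'$ on $U_1$ to $h_0$ outside $U_2$ with a fixed cutoff function. The resulting metric $\hat h_\nu$ is adapted, and $K_{\hat h_\nu}$ vanishes on $U_1$ and tends to $0$ uniformly. We have $\int\tr K_{\hat h_\nu}=0$, because $\deg E_\nu+\sum m_a'\alpha_a=0$. After multiplying $\hat h_\nu$ by smooth functions on $X$ that tend to $1$, we may also assume $\tr K_{\hat h_\nu}=0$.

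Remove disjoint $\epsilon$-discs around the punctures, and solve the Dirichlet problem on the rest of $X$ with boundary values $\hat h_\nu$. Write the solution as $\hat h_\nu e^{s}$. Then $\tr s=0$ by the maximum principle. We claim that $\ell=\sup|s|$ tends to $0$ as $\nu\to\infty$, uniformly in $\epsilon\le\epsilon_\nu$, where $\epsilon_\nu\to0$ is any admissible sequence of radii.

The argument follows \cite{UY,Si1}. Suppose that $\ell\ge\ell_0>0$ along a sequence. By Theorem \ref{known}(3), $\|D''(s/\ell)\|\to0$. The same holds for $D'$, since $s$ is self-adjoint. So $s/\ell$ subconverges in $L^2_{loc}$ to a trace-free section killed by $D'$ and $D''$, which is zero by Lemma \ref{poincare}.

On the other hand, $\sigma=\sigma(\hat h_\nu e^s,\hat h_\nu)$ is subharmonic in $U_1$ and vanishes on the small circles. So it attains its maximum on $X\setminus U_1$. Let $X'\subset X\setminus D$ be a compact neighborhood of this set. Theorem \ref{known}(1) and the mean value inequality give
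\[
\sup\sigma\le C\int_{X'}|s|+C\sup|K_{\hat h_\nu}|=o(\ell).
\]
But $\sup\sigma\ge c\,\ell$ when $\ell\ge\ell_0$. This proves the claim. Letting $\epsilon\to0$, we obtain harmonic metrics $h_\nu$ with $\sup\sigma(h_\nu,\hat h_\nu)\to0$.
\end{proof}

The sequence $b_\nu$ was arbitrary and simplicity is an open condition. So, after shrinking the chart, every $(E_b,\theta_b)$ belongs to $\mc M_{\tau_t}$ if $t\neq0$, and to $\mc M_\tau$ if $t=0$. Its harmonic metric, suitably normalized, converges to $h_0$ as $b\to0$.

\section{Convergence of the moduli spaces}\label{s6}

\subsection{Tangent vectors near a collision}

We keep the subsequence of Section \ref{s5}. Let $v$ be a constant vector field on $B$. It defines a tangent vector to the moduli space at each $b$. A dot denotes the derivative along $v$.

\begin{lemma}\label{tangent}
There are representatives $\eta_\nu$ of $v$ at $b_\nu$, and $\eta_0$ at $b=0$, such that $\eta_\nu\to\eta_0$ smoothly on compact subsets of $X\setminus D$ and
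\begin{equation}\label{noloss}
\lim_{\rho\to0}\ \limsup_{\nu\to\infty}\int_{|z|<\rho}|\eta_\nu|^2_{h_\nu}=0 .
\end{equation}
\end{lemma}

\begin{proof}
By Proposition \ref{global}, we may measure norms on $U_1$ with $k_\nu$. Let $\eta^{\rm fr}$ be the derivative of $\bar\partial+\theta$ in the trivialization fixed in Section \ref{s4}. On an untwisted block it is $\dot\varphi_b$, which is uniformly bounded. On a twisted block it is $\dot Ydz$, which we will replace by a better form. In what follows $A$, $\nabla$ and $D'$ are taken for the harmonic metric $k_b$ of this block, and functions on $\Sigma_b$ act by multiplication.

\emph{Step 1: a harmonic form with small norm.} Let $f(w)=\int_0^w\dot\gamma_b\,dw$, and let $G$ be multiplication by $f$. Then $D''G=0$. At each puncture $G$ is diagonal and holomorphic, so $|G|$ is bounded. By \eqref{bochner}, $|G|^2$ extends to a subharmonic function on $U_3$. Integrating \eqref{bochner} against a cutoff function and using the maximum principle, we get
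\begin{equation}\label{cacc}
\int_{|z|<\rho}|D'G|^2\le C\sup_{|z|=2\rho}|G|^2
\end{equation}
with an absolute constant $C$. As $\nu\to\infty$, the right side tends to its value at $b=0$. That value is $O(\rho^{2/r})$, because $k_0$ is adapted and $f(0)=0$.

\emph{Step 2: comparison with $\dot Ydz$.} Regard $f$ as a function on the surface $S_t$ near $\Sigma_b$, independent of $\xi$. Away from the punctures it is a function $f(z,y)$, and $G=f(z,Y)$. The point of $\Sigma_b$ with fixed $w$ moves with velocity $\dot\gamma_b\partial_\xi$, which is the Hamiltonian vector field of $f$. Since $\omega=dy\wedge dz$, we have
\[
\dot y=f_z,\qquad \dot\pi=-f_y\qquad\text{on }\Sigma_b .
\]
Differentiating the identity $y_b(w)w^l=\sum_{l'}(Y_b)_{l'l}(\pi_b(w))\,w^{l'}$ gives $\dot Y=\dot y-\dot\pi\,\partial_zY$. By \eqref{hitchin},
\begin{equation}\label{first}
\dot Ydz+D''(\dot\pi A)=\dot y\,dz-\dot\pi\,D'Y=f_z\,dz+f_y\,D'Y .
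\end{equation}
Put $R=(u-Y)^{-1}$. For an endomorphism $M$ define
\[
Q(M)=\frac1{2\pi i}\oint f(z,u)\,R^2MR\,du,
\]
where the contour encloses the spectrum of $Y$. The operator $Q$ commutes with $D''$. Cauchy's formula for $G$ and the identity $R(D'Y)R-R^2D'Y=-R^2[Y,D'Y]R$ give
\[
D'G=f_z\,dz+f_y\,D'Y-Q([Y,D'Y]).
\]
By \eqref{hitchin} again, $[Y,D'Y]=D''(\nabla Y)$. Holomorphic functions on $\Sigma_b$ are killed by $D''$. Combining this with \eqref{first}, we obtain away from the punctures
\begin{equation}\label{homotopy}
D'G=\dot Ydz+D''s,\qquad
s=\Big(\dot\pi A-\sum_a\alpha_a\frac{\dot\zeta_a}{\zeta_a}\Big)-\Big(Q(\nabla Y)+\frac12f_{zy}\Big),
\end{equation}
where $\zeta_a$ is restricted to $\Sigma_b$. This formula shows that $s_\nu\to s_0$ smoothly on compact subsets of $U_3\setminus\{p\}$.

\emph{Step 3: the diagonal part of $s$ is square integrable at each puncture.} Suppose first that $t=0$. Then $z=w^r$, so on each sheet $f$ depends on $z$ alone. Hence $\dot\pi$, $f_{zy}$ and the diagonal part of $Q(\nabla Y)$ vanish. The function $\dot\zeta_a/\zeta_a$ is holomorphic, as $\zeta_a$ is a fixed power of $w$ times a unit.

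Now suppose $t\ne0$, and consider the summand $V_a$ of the block at a puncture $z_i$. By Theorem \ref{known}(1), the diagonal part of $A$ on $V_a$ is $\alpha_a/(z-z_i)$ plus an $L^2$ term. There $\zeta_a$ is $z-z_i$ times a unit, and the other $\zeta_{a'}$ are units. So the poles in the first bracket of \eqref{homotopy} cancel.

For the second bracket, put $y_0=\mu_a/(z-z_i)$. Then $(z,\tilde y)=(z,y-y_0)$ are coordinates on $S_t$ along the exceptional line, and $f=\tilde f(z,\tilde y)$ is holomorphic up to $z=z_i$. On $V_a$, the matrix $Y-y_0$ is holomorphic. Hence $Q$ is bounded on $\End V_a$, and the diagonal part of $\nabla Y$ is $y_0'$ plus an $L^2$ term. Since $Q(1)=\frac12f_{yy}$, the diagonal part of the second bracket is, up to an $L^2$ term,
\[
\tfrac12(f_{yy}\,y_0'+f_{zy})=\tfrac12\tilde f_{z\tilde y},
\]
which is holomorphic.

\emph{Step 4: conclusion.} Extend $s$ by zero on the untwisted blocks. Let $\chi$ be a cutoff function equal to $1$ on $U_1$ and supported in $U_2$, and put $\eta=\eta^{\rm fr}+D''(\chi s)$. On $U_1$ this is the direct sum of the forms $\dot\varphi_b$ and $D'G$. So it is $L^2$, and \eqref{noloss} follows from \eqref{cacc}. The convergence follows from Step 2.

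The form $\eta^{\rm fr}$ differs from the form used to define \eqref{metric} by $D''s''$, where $s''$ is smooth on $X$ and holomorphic near the punctures. For $t=0$ we can take $s''=0$, and for $t\ne0$ its diagonal part is bounded. By Step 3 and Lemma \ref{exact}, $\eta$ is a representative of $v$.
\end{proof}

\subsection{The limit of the Hitchin metrics}

\begin{prop}\label{continuity}
In the chart $\DD\times B$, we have $g_b\to g_0$ and $\Omega_b\to\Omega_0$ as $b\to0$.
\end{prop}

\begin{proof}
It suffices to show this along a subsequence of any sequence. For $\Omega$ it follows at once from Lemma \ref{tangent}. That lemma also gives $\|\eta_\nu+D''s\|\to\|\eta_0+D''s\|$ for every $s\in C_c^\infty(X\setminus D)$. Hence $\limsup g_\nu(v,v)\le g_0(v,v)$.

For the reverse inequality, choose $s_\nu$, compactly supported away from the punctures of $E_\nu$, with $\|\eta_\nu+D''s_\nu\|^2\le g_\nu(v,v)+1/\nu$. Then $\|D's_\nu\|=\|D''s_\nu\|$ is bounded. By Lemmas \ref{poincare} and \ref{exact}, $D''s_\nu$ subconverges weakly on compact sets to some $D''s\in\mc B$. Therefore
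\[
g_0(v,v)\le\|\eta_0+D''s\|^2\le\liminf g_\nu(v,v).\qedhere
\]
\end{proof}

\begin{thm}\label{main}
Let $\tau$ be a type satisfying Hypothesis \ref{hyp}, with $\mc M_\tau\ne\emptyset$. Let $\tau_t$ be the tame types of Section \ref{s4}, for any choice of the centers made there and any weights satisfying \eqref{weights}. Then $\dim\mc M_{\tau_t}=\dim\mc M_\tau$. For every relatively compact open set $W\subset\mc M_\tau$ and all small $t\neq0$, there are smooth open embeddings $\Phi_t:W\to\mc M_{\tau_t}$ with the following properties as $t\to0$.
\begin{enumerate}
\item For each $x\in W$, the harmonic bundle $\Phi_t(x)$ converges to $x$, up to isomorphism, smoothly on compact subsets of $X\setminus D$.
\item The pullbacks by $\Phi_t$ of the metric, the complex structure and the holomorphic symplectic form converge in $C^\infty$ to those of $\mc M_\tau$.
\end{enumerate}
In particular, $\mc M_\tau$ is hyperk\"ahler and is a smooth pointed Cheeger--Gromov limit of the hyperk\"ahler manifolds $\mc M_{\tau_t}$.
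\end{thm}

\begin{proof}
Let $\mc M$ be the union of the charts $\DD\times B$ around the points of $\mc M_\tau$, shrunk as at the end of Section \ref{s5}. Its points are stable Higgs bundles. If two of them cannot be separated, they lie over the same $t$, and by semicontinuity there is a nonzero morphism between them. This is an isomorphism by stability. So $\mc M$ is a Hausdorff complex manifold, and $\mc M\to\DD$ is a submersion. Its central fiber is $\mc M_\tau$, and its other fibers are open in $\mc M_{\tau_t}$.

Choose a smooth horizontal distribution, and let $\Phi_t$ be parallel transport along the segment from $0$ to $t$. In each chart $\Phi_t$ converges smoothly to the identity. This gives the convergence of the complex structures, and (1) follows from Proposition \ref{global}.

Proposition \ref{continuity} holds at every point of $\mc M_\tau$. So in each chart the tensors $g$ and $\Omega$ on $\{t\}\times B$ converge locally uniformly to those on $\{0\}\times B$. The forms $\Omega$ are holomorphic for $t\ne0$, so they converge smoothly. The metrics for $t\ne0$ are Ricci-flat and K\"ahler. They are locally uniformly equivalent to the Euclidean metric, since the limit is continuous and positive definite. Such metrics satisfy uniform interior estimates of all orders (see \cite{SW}), so they too converge smoothly. The other two complex structures are determined by $g$ and $\Omega$.
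\end{proof}

\begin{rem}
The number $k_p$ of punctures colliding at $p$ cannot be lowered. Suppose that tame Higgs bundles with $k$ poles $z_i\to p$ converge on a punctured disc around $p$. The characteristic polynomials of $\prod_i(z-z_i)Y$ are holomorphic on the disc, so they converge there. Hence $z^k$ times any eigenvalue of the limit is bounded.
\end{rem}

\subsection{The Painlev\'e spaces}

Take $X=\mathbb P^1$, $n=2$ and $\sum k_p=4$. Suppose that at each $p$ the difference of the two eigenvalues of $Y$ has a pole of order $k_p$, or of order $k_p-\frac12>1$. The wild possibilities for these orders are
\[
(2,1,1),\ (\tfrac32,1,1),\ (2,2),\ (2,\tfrac32),\ (\tfrac32,\tfrac32),\ (3,1),\ (\tfrac52,1),\ (4),\ (\tfrac72).
\]
They are the types of the rank two linear problems for the Painlev\'e equations I to V.

\begin{cor}\label{painleve}
Every nonempty Hitchin space of one of these nine types is a smooth pointed Cheeger--Gromov limit, as a hyperk\"ahler manifold, of rank two tame Hitchin spaces of the four-punctured sphere with regular semisimple residues.
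\end{cor}

\begin{proof}
Hypothesis \ref{hyp} holds in rank two, and $D_t$ has four points. The spectral curve in the ruled surface is smooth over $D$. The number $m_a'$ is the multiplicity of its strict transform at $q_a$, so $m_a'=1$ for all $a$. Thus each of the four residues has two distinct eigenvalues, and Theorem \ref{main} applies.
\end{proof}

\end{document}
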